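\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title[Complex moments and the third cumulant]{The Keating--Snaith conjecture on a complex line and the third cumulant of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Riemann Hypothesis for $L$-functions of degrees one and two, we prove the Keating--Snaith asymptotic for the mean of $L(\frac12+it,\chi)^z\,\overline{L(\frac12+it,\chi)}{}^2$ at height $T$, for every complex $z$ with $\Re z\ge-2$. We need an additional average over conductors, but only up to a power of $\log T$. This covers mixed moments of arbitrarily high degree, with all their lower order terms. It also determines every holomorphic cumulant of $\log L$ under the weight $|L|^4$, including the random matrix constant in the third one. No conjecture on correlations of zeros or of primes is used.
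\end{abstract}

\maketitle

\section{Introduction}

The predictions of Keating and Snaith \cite{KS} for the values of the Riemann zeta function descend from one formula in two complex variables. If $Z=\det(1-U)$, with $U$ a Haar distributed matrix in $U(N)$, then for $\Re(z+z')>-1$
\[
\EE\big[Z^z\,\overline Z{}^{z'}\big]=\prod_{j=1}^N\frac{\Gamma(j)\Gamma(j+z+z')}{\Gamma(j+z)\Gamma(j+z')}\sim g(z,z')N^{zz'}.
\]
Here $g(z,z')=G(1+z)G(1+z')/G(1+z+z')$, and $G$ is the Barnes function. The corresponding conjecture reads
\begin{equation}\label{KS}
\frac1T\int_T^{2T}\zeta(\tfrac12+it)^z\,\zeta(\tfrac12-it)^{z'}\,dt\sim g(z,z')\,a(z,z')(\log T)^{zz'},
\end{equation}
where, with $d_z(n)$ the Dirichlet coefficients of $\zeta(s)^z$,
\begin{equation}\label{arith}
a(z,z')=\prod_p\Big(1-\frac1p\Big)^{zz'}\sum_{j\ge0}\frac{d_z(p^j)d_{z'}(p^j)}{p^j}.
\end{equation}
The diagonal $z=z'$ is the usual moment conjecture. The Taylor coefficients at the origin are the moments of $\log\zeta$.

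The leading behaviour of the latter is given by Selberg's central limit theorem \cite{Se}. The factor $g$ is seen only in their lower order terms. For the second moment these were found by Goldston \cite{Go} and by Lugar, Milinovich and Quesada-Herrera \cite{LMQ}, on the Riemann Hypothesis (RH) and the pair correlation conjecture. Fazzari and Gerspach \cite{FG1} evaluated the third moment, assuming in addition a triple correlation conjecture and a twisted pair correlation conjecture. All these conjectures are known only for restricted Fourier support; see \cite{FG2} for the twisted case.

It is natural to ask how much of \eqref{KS} can be proved with no hypothesis on the spacing of zeros. On RH the lines $z'=0$ and $z'=1$ are easy. On the second of them, the functional equation turns the integral into a mean of $d_{z+1}(n)$. The next line, $z'=2$, contains Ingham's fourth moment and is much harder. There the functional equation leads to
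\begin{equation}\label{expsum}
\sum_{n\asymp x}d_{z+2}(n)\,e(-2\sqrt n),\qquad x\asymp T^2,
\end{equation}
and the expected main term is $x^{3/4}$ times a power of $\log x$. The bound supplied by RH has the same exponent. Lowering the exponent $3/4$ in the analogous sum over primes is the problem behind Hypothesis S of Iwaniec, Luo and Sarnak \cite{ILS}. Put differently, one needs the fourth moment of $\zeta$ twisted by a Dirichlet polynomial of length $T^2$, whereas Bettin and Fazzari \cite{BF} reach length $T^{1/2-\eps}$.

We show that a very short average over Dirichlet characters removes this obstacle. Fix smooth functions $W,w\ge0$, supported in $[1,2]$ and of integral $1$. For $2\le Q\le T$ and $T$ large, put $\LL=\log(QT)$ and
\[
\langle F\rangle:=\frac1{QT}\sum_q\frac{W(q/Q)}{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}\int_{\mathbb R}F(t,\chi)\,w(t/T)\,dt,
\]
where the star restricts to primitive characters. We abbreviate $L=L(\frac12+it,\chi)$ and $L^z=\exp(z\log L)$, the logarithm being defined by continuous variation from $+\infty+it$.

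For a character modulo $q$, the predicted arithmetic factor is \eqref{arith} with the sum over $j$ replaced by $1$ at the primes $p\mid q$. In our average the conditions $p\nmid q$ and $p\mid q$ have local densities $1-1/p$ and $(p^2-p-1)/p^3$. So the predicted factor for $z'=2$ is
\[
\mathfrak a(z):=\prod_p\bigg(\Big(1-\frac1p\Big)^{z}\Big(1+\frac{z-1}p\Big)+\Big(1-\frac1p\Big)^{2z}\,\frac{p^2-p-1}{p^3}\bigg).
\]
Note also that $g(z,2)=1/(\Gamma(z+1)\Gamma(z+2))$.

By GRH we mean the Riemann Hypothesis for Dirichlet $L$-functions, and for the $L$-functions of holomorphic and Maass newforms with trivial character. We assume neither the Ramanujan conjecture nor Selberg's eigenvalue conjecture.

\begin{theorem}\label{Main}
Assume GRH and let $\eps>0$. Uniformly for $2\le Q\le T$ and for $z$ in a compact subset of the half-plane $\Re z\ge-2$, we have
\[
\big\langle L^z\,\overline L{}^2\big\rangle=\frac{\mathfrak a(z)}{\Gamma(z+1)\Gamma(z+2)}\,\LL^{2z}+O\big(\LL^{2\Re z-1}+Q^{-1/2+\eps}\LL^{\nu}\big),
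\]
where $\nu=\max\{\frac14|z+2|^2,\frac12(\Im z)^2\}$.
\end{theorem}

For real $z$, the error is $o(\LL^{2z})$ as soon as $Q\ge(\log T)^{(z-2)^2/2+\eps}$. For example, conductors of size $(\log T)^{2+\eps}$ suffice for the moment of degree six,
\[
\big\langle L^2|L|^4\big\rangle\sim\frac{\mathfrak a(4)}{2880}\,\LL^8.
\]
To the left of $\Re z=-2$, even the convergence of the integrals depends on the multiplicities of the zeros.

At $z=2$ the integrand is positive, and the Taylor coefficients there are moments of $\log L$ for the probability measure $F\mapsto\langle F|L|^4\rangle/\langle|L|^4\rangle$. Central limit theorems for $\zeta$ under such weights are due to Fazzari \cite{Fa}. Let $\kappa_j$ be the $j$-th cumulant of the complex random variable $\log L$ under this measure, that is, the $j$-th derivative of $\log\EE[e^{\xi\log L}]$ at $\xi=0$. Write $\psi=\Gamma'/\Gamma$.

\begin{corollary}\label{Cum}
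Assume GRH. For fixed $j\ge1$ and $Q\le T$ sufficiently large,
\begin{align*}
\kappa_j={}&2\cdot\mathbf 1_{j=1}\log\LL+(\log\mathfrak a)^{(j)}(2)-\psi^{(j-1)}(3)-\psi^{(j-1)}(4)\\
&+O\big((\log\LL)^{j/2}(Q^{-1/2+\eps}+\LL^{-1})\big).
\end{align*}
In particular, let $\mathcal X$ and $\mathcal Y$ be the centred real and imaginary parts of $\log L$. If $Q\ge(\log\log T)^4$, then
\[
\EE[\mathcal X^3]-3\,\EE[\mathcal X\mathcal Y^2]=(\log\mathfrak a)'''(2)+\Big(4\zeta(3)-\frac{247}{54}\Big)+o(1).
\]
\end{corollary}

As in \cite{FG1}, the answer is the sum of a constant coming from the primes and a constant coming from random matrices. Here the second constant is derived without assuming any random matrix behaviour.

For integer $z$ we obtain all the lower order terms.

\begin{theorem}\label{Integer}
Assume GRH and fix an integer $z\ge0$. Let $P_z$ be the polynomial of degree $2z$ defined in \eqref{Pz}. For $2\le Q\le T$,
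\[
\big\langle L^z\,\overline L{}^2\big\rangle=\iint W(x)w(y)P_z\Big(\log\frac{xyQT}{2\pi}\Big)dx\,dy+O\big(Q^{-1/2+\eps}\LL^{\nu}+T^{-1/50}\big).
\]
\end{theorem}

This is the polynomial predicted by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}; see Remark \ref{Recipe}. When $Q$ is an arbitrarily small power of $T$, the error term saves a power of $T$.

We stress what is not proved. We do not obtain \eqref{KS} for $\zeta$ alone, nor a new absolute moment. The unweighted third moment of \cite{FG1} remains conditional on correlation conjectures.

The closest earlier results on moments of high degree are the sixth and eighth moments of Conrey, Iwaniec and Soundararajan \cite{CIS}, Chandee and Li \cite{CL}, and Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR}. They concern the opposite regime, in which the height is bounded and the conductors carry the whole average. The Kuznetsov formula is used in that regime in \cite{CLMR}, and for a mixed moment by Ghosh and Mitra \cite{GM}. We know of no published result like Theorem \ref{Main} for $Q=T^{o(1)}$.

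The idea of the proof is as follows. By the functional equation, $\overline L{}^2$ is $L^2$ times the square of a root number. The average over characters turns this square into a Kloosterman sum, and the average over $t$ produces the phase in \eqref{expsum}. That phase is the oscillation of the Bessel kernel in the Kuznetsov formula. Hence the sum over all moduli $q\asymp Q$ equals a single average over about $T$ automorphic forms. On GRH the cusp forms contribute a power of $\log T$, while the Eisenstein series give a main term proportional to $Q$. The same link between twisted functional equations and the trace formula is used, in the other direction, in Venkatesh's proof of the converse theorem \cite{Ve}. Our bound for the cusp forms follows the methods of Soundararajan \cite{So} and Harper \cite{Ha}, with truncated exponentials as in \cite{RS}.

Section \ref{SecPrelim} contains the spectral expansion and the auxiliary estimates. Sections \ref{SecCusp} and \ref{SecEis} treat its two parts, and the results above are deduced in Section \ref{SecProofs}.

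\section{Preliminary estimates}\label{SecPrelim}

From now on we assume GRH and write $k=z+2$. Thus $\Re k\ge0$ and $k$ is bounded. Implied constants may depend on $W$, $w$, $\eps$ and this bound. We write $\widetilde\phi(u)=\int_0^\infty\phi(x)x^{u-1}dx$. The Kloosterman sum is $S(m,n;c)$, and $R_b(n)=S(n,0;b)$ is the Ramanujan sum.

\subsection{Approximation of the moment by sums of Kloosterman sums}

Put
\[
h(x):=\frac{\sqrt{\pi/2}}{T}\,e^{-i(x+\pi/4)}x^{1/2}\,w\Big(\frac x{2T}\Big).
\]

\begin{lemma}\label{Kloos}
Up to an error $O(T^{-1+\eps})$, the moment $\langle L^z\overline L{}^2\rangle$ equals
\[
\frac1Q\sum_{b\le2Q}\frac{\mu^2(b)}{\varphi(b)}\sum_n\frac{d_k(n)R_b(n)}{\sqrt n}\sum_{(c,b)=1}\frac{S(\overline b{}^2,n;c)}{bc}\,W\Big(\frac{bc}Q\Big)h\Big(\frac{4\pi\sqrt n}{bc}\Big).
\]
\end{lemma}

\begin{proof}
Let $\tau(\chi)$ be the Gauss sum. For $t\asymp T$ and either parity of $\chi$, the functional equation and Stirling's formula give
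\[
\overline L{}^2=-i\,\frac{\tau(\overline\chi)^2}q\Big(\frac{qt}{2\pi e}\Big)^{2it}L^2\,\big(1+O(1/T)\big).
\]
The integral $\widetilde h(2it)$ has its stationary point at $x=2t$. Stationary phase for $T/2\le t\le3T$, and integration by parts elsewhere, show that
\[
\frac T\pi\Big(\frac q{4\pi}\Big)^{2it}\widetilde h(2it)=-i\Big(\frac{qt}{2\pi e}\Big)^{2it}w\Big(\frac tT\Big)+O\Big(\frac{T}{T^2+t^2}\Big).
\]
Littlewood's bounds for $\log|L|$ and $\arg L$ give $L(s,\chi)^k\ll(q(1+|s|))^\eps$ for $\Re s\ge\frac12$. Hence, up to $O(T^{-1+\eps})$, the integral $T^{-1}\int L^z\overline L{}^2w(t/T)\,dt$ equals
\[
\frac{\tau(\overline\chi)^2}{\pi q}\int_{\mathbb R}\Big(\frac q{4\pi}\Big)^{2it}\widetilde h(2it)L^k\,dt=\frac{\tau(\overline\chi)^2}q\sum_n\frac{d_k(n)\chi(n)}{\sqrt n}\,h\Big(\frac{4\pi\sqrt n}q\Big).
\]
Here we moved the contour to $\Re s=2$ and used Mellin inversion. It remains to show that
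\[
\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}\tau(\overline\chi)^2\chi(n)=\sum_{\substack{bc=q\\(b,c)=1}}\frac{\mu^2(b)R_b(n)}{\varphi(b)}S(\overline b{}^2,n;c).
\]
Both sides satisfy $F(n;q_1q_2)=F(n\overline q_2^{\,2};q_1)F(n\overline q_1^{\,2};q_2)$ for coprime $q_1,q_2$, so we may take $q=p^j$. Without the star, the left side is $\mathbf 1_{p\nmid n}S(1,n;q)$. If $j\ge2$, the imprimitive Gauss sums vanish and $S(1,n;q)=0$ for $p\mid n$. If $j=1$, the left side is
\[
\mathbf 1_{p\nmid n}\Big(S(1,n;p)-\frac1{p-1}\Big)=S(1,n;p)+\frac{R_p(n)}{p-1}.\qedhere
\]
\end{proof}

\subsection{Estimates involving automorphic forms}

Let $b\le2Q$ be squarefree and $N=b^2$. We write $\int\cdots df$ for the sum over orthonormal bases of holomorphic and Maass cusp forms on $\Gamma_0(N)$, plus the sum over cusps of the integrals $\int_{\mathbb R}dr/\pi$ over Eisenstein series. Let $r_f$ be the spectral parameter, with $r_f=\ell$ for a form of weight $2\ell$.

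Let $\rho_f(n)$ be the $n$-th Fourier coefficient at infinity. We include in it the usual factors $(\cosh\pi r_f)^{-1/2}$ for Maass forms and $((2\ell-1)!/(\pi(4\pi n)^{2\ell-1}))^{1/2}$ for holomorphic forms. Let $\rho'_f(n)$ be the coefficient of the image of $f$ under the Fricke involution. The Kuznetsov formula for the cusps $\infty$ and $0$ (see \cite[Theorem 1]{DI} and \cite{KY}, and \cite[Theorem 2.3]{Mo} for our normalisation of the kernel) states that for $\phi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{Kuz}
\sum_{(c,b)=1}\frac{S(\overline b{}^2,n;c)}{bc}\,\phi\Big(\frac{4\pi\sqrt n}{bc}\Big)=\int\overline{\rho'_f(1)}\,\rho_f(n)\,\widehat\phi(f)\,df.
\end{equation}
Here $\widehat\phi(f)=\int_0^\infty B(x)\phi(x)\,dx/x$. The kernel is $B=(-1)^\ell J_{2\ell-1}$ in weight $2\ell$, and otherwise, with $r=r_f$,
\begin{equation}\label{kernel}
B(x)=\frac{\pi i}{2\sinh\pi r}\big(J_{2ir}(x)-J_{-2ir}(x)\big)=\int_{\mathbb R}\cos(x\cosh y)e^{2iry}\,dy.
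\end{equation}
In this case we also write $\widehat\phi(r)$.

The cusps are the fractions $a/v$, with $v\mid N$ and $a$ a unit modulo $g=(v,N/v)$. The Eisenstein series at $a/v$ has coefficients \cite[\S3]{CI}
\begin{equation}\label{EisCoef}
n^{ir}\Big(\frac g{vN}\Big)^{1/2+ir}\sum_{(c,N/v)=1}\frac1{c^{1+2ir}}\sum_{\substack{\delta\bmod cv,\ (\delta,cv)=1\\c\delta\equiv a\bmod g}}e\Big(-\frac{n\delta}{cv}\Big),
\end{equation}
understood by analytic continuation. For each $v$ we make a unitary change of basis, summing over $a$ against $\varphi(g)^{-1/2}\eta(a)$, with $\eta$ a character modulo $g$. We call the resulting series \emph{principal} if $\eta$ is principal. The symbol $\int^\flat$ means that the principal Eisenstein series are omitted.

These Eisenstein series are eigenfunctions of the Hecke operators $T_n$ with $(n,b)=1$ (see \cite{Yo}), and we choose the cusp forms to be so as well. The eigenvalues $\lambda_f(n)$ are real, and
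\begin{equation}\label{Hecke}
\rho_f(mn)=\rho_f(m)\lambda_f(n)\qquad(m\mid b^\infty,\ (n,b)=1).
\end{equation}
The same holds for $\rho_f'$. For $f$ not principal, let $L(s,f)$ be the $L$-function of the underlying newform. For an Eisenstein series it is a product of two shifted Dirichlet $L$-functions with non-trivial primitive characters. In all cases $L(s,f)$ is entire, has conductor at most $N$, and satisfies the Riemann Hypothesis. By Kim and Sarnak \cite{Ki}, its local parameters are at most $p^{7/64}$ in modulus, and $|\Im r_f|\le7/64$.

\begin{lemma}\label{Sieve}
Let $K\ge1$ and $M\le K^{1/3}$. Uniformly in $b$,
\[
\int_{|r_f|\le K}\Big|\sum_{n\le M}\alpha_n\rho_f(n)\Big|^2df\ll K^2\sum_{n\le M}|\alpha_n|^2.
\]
Moreover $\int_{|r_f|\le K}|\rho_f(m)|^2df\ll K^2+m^{1+\eps}$ for every $m\ge1$. Both bounds also hold for $\rho'_f$.
\end{lemma}

\begin{proof}
The second bound is a case of the spectral large sieve \cite[Theorem 2]{DI}. We prove the first directly, since we cannot afford a logarithm from a dyadic decomposition.

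For the Maass forms and Eisenstein series, insert the weight $e^{-r^2/K^2}$, open the square and apply \cite[Theorem 16.3]{IK}. The diagonal is $O(K^2)$. Move the integral defining the Bessel transform to $\Re(2ir)=3/4$, and use $J_\mu(x)\ll x^{\Re\mu}/|\Gamma(\mu+\frac12)|$. This shows that the transform is $O(x^{3/4}K^{5/4})$. By Weil's bound, the Kloosterman terms contribute $O(K^{5/4}M^{5/4})$ for each pair $m,n\le M$.

For the holomorphic forms, sum Petersson's formula over $\ell\le K$. The diagonal is again $O(K^2)$. Since $\sum_\ell\ell|J_{2\ell-1}(x)|\ll x+x^2$, the Kloosterman terms contribute $O(M^{5/2})$ for each pair.

The total is $\ll(K^2+K^{5/4}M^{9/4}+M^{7/2})\sum|\alpha_n|^2$, as required. The last assertion holds because the Fricke involution is unitary and preserves $r_f$.
\end{proof}

\begin{lemma}\label{Bessel}
Let $h_u(x)=h(x)(x/2T)^u$, with $0\le\Re u\le3$. For each fixed $j\ge0$,
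\[
\widehat h_u(f)\ll T^{-1}(1+|u|)^{2j+2}\big(1+|r_f|^2/T\big)^{-j}.
\]
The same bound holds for $\widehat h_u(r)$ in the strip $|\Im r|\le1/5$. For $|r|\le1/4$ and bounded $u$,
\[
\widehat h_u(r)=\frac\pi{2T}\,\widetilde w(u)+O(T^{-2}).
\]
\end{lemma}

\begin{proof}
Apply the second derivative test on unit intervals in \eqref{kernel}. For $|\Im r|\le1/5$ this gives
\[
B(x)\ll x^{-1/2}\sum_{m\ge0}e^{(2/5-1/2)m}\ll x^{-1/2}.
\]
On the support of $h$ we also have $J_{2\ell-1}(x)\ll x^{-1/2}$ for $\ell\le T/2$, and $|J_{2\ell-1}|\le1$ always.

The operator $\mathcal D=x^2\partial^2+x\partial+x^2$ is symmetric for the measure $dx/x$. It multiplies $B$ by $-4r^2$ or by $(2\ell-1)^2$. Also
\[
\mathcal D\big(e^{-ix}x^{-1/2}F\big)=e^{-ix}x^{-1/2}\big(x^2F''-2ix^2F'+\tfrac14F\big),
\]
so that $\mathcal D^jh_u\ll T^{j-1/2}(1+|u|)^{2j}$. The first claim follows on moving $\mathcal D^j$ from $B$ to $h_u$. For $\ell>T/2$ we use $\mathcal D^{j+1}$ instead.

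For $|r|\le1/4$, Hankel's expansion gives $B(x)=\sqrt{2\pi/x}\,\cos(x+\pi/4)+O(x^{-3/2})$. The non-oscillating half of $Bh_u$ yields the stated main term, and the other half is handled by parts.
\end{proof}

We now separate the factor $W(bc/Q)$ in Lemma \ref{Kloos} by Mellin inversion, and apply \eqref{Kuz} to $h_u$. With
\[
Y:=\frac{QT}{2\pi},\qquad s:=\frac{1+u}2,
\]
we find that $\langle L^z\overline L{}^2\rangle$ equals, up to $O(T^{-1+\eps})$,
\begin{equation}\label{Spectral}
\frac1Q\sum_{b\le2Q}\frac{\mu^2(b)}{\varphi(b)}\int_{(3)}\widetilde W(u)Y^u\int\widehat h_u(f)\,\overline{\rho'_f(1)}\sum_n\frac{d_k(n)R_b(n)\rho_f(n)}{n^s}\,df\,\frac{du}{2\pi i}.
\end{equation}
This converges absolutely by the last two lemmas. Write it as $\mathcal I_0+\mathcal I^\flat$, where $\mathcal I_0$ is the contribution of the principal Eisenstein series.

\subsection{Bounds in terms of sums over primes}

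For $f$ not principal, let
\[
D_f(s):=\sum_{(n,b)=1}\frac{d_k(n)\lambda_f(n)}{n^s},\qquad V_p:=\Re\bigg(k\Big(\frac{\lambda_f(p)}{p^s}+\frac{\lambda_f(p^2)}{2p^{2s}}\Big)\bigg)\quad(p\nmid b),
\]
and let $V_p=0$ for $p\mid b$. By a \emph{remainder of length $x$} we mean a sum
\[
\sum_{p\le x,\ p\nmid b}\frac{\log p}{\log x}\Big(\frac{\beta_p\lambda_f(p)}{\sqrt p}+\frac{\beta'_p\lambda_f(p^2)}p\Big)
\]
with real coefficients $\beta_p,\beta_p'\ll1$ that do not depend on $f$.

\begin{lemma}\label{Primes}
The function $D_f$ is holomorphic in $\Re s>\frac12$. For $\frac12+\frac1\LL\le\Re s\le2$,
\begin{equation}\label{Lind}
D_f(s)\ll\big(T(1+|r_f|)(1+|s|)\big)^\eps.
\end{equation}
Let $\Re s=\frac12+\frac1\LL$, $|\Im s|\le T$ and $2\le x\le T$. There are four remainders $U_{x,1},\dots,U_{x,4}$ of length $x$ such that, for $|r_f|\le T$,
\begin{equation}\label{Major}
|D_f(s)|\ll b^\eps\,\big|\zeta(2s)^{-k^2/2}\big|\exp\bigg(\sum_{p\le x}V_p+\max_iU_{x,i}+O\Big(\frac{\log T}{\log x}\Big)\bigg).
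\end{equation}
\end{lemma}

\begin{proof}
Comparing the coefficients of $p^{-s}$ and $p^{-2s}$, and using $3(\frac12-\frac7{64})>1$, we get
\begin{equation}\label{Factor}
D_f(s)=L(s,f)^k\,\zeta(2s)^{-k(k-1)/2}E_f(s).
\end{equation}
Here $E_f$ is holomorphic in $\Re s>\frac12$ and $|E_f|\le e^{O(\omega)}$, where $\omega=1+\sum_{p\mid b}p^{-1/3}$. Note that $e^{O(\omega)}\ll b^\eps$.

Write $L(s)=L(s,f)$ and $-L'/L(s)=\sum\Lambda_f(n)n^{-s}$. Let $\rho$ run over all zeros of $L$, including the trivial ones, so that $(L'/L)'(s)=-\sum_\rho(s-\rho)^{-2}$. For $x\ge2$, Perron's formula gives
\begin{equation}\label{Explicit}
P(s):=\sum_{n\le x}\frac{\Lambda_f(n)}{n^s}\frac{\log(x/n)}{\log x}=-\frac{L'}L(s)-\frac{(L'/L)'(s)}{\log x}-\frac1{\log x}\sum_\rho\frac{x^{\rho-s}}{(\rho-s)^2}.
\end{equation}
Let $\frac12<\Re s\le2$, and put
\[
s_0=s+\frac4{\log x},\qquad\Sigma=\sum_\rho\frac1{|s_0-\rho|^2},\qquad\mathcal C=\log\big(T(1+|r_f|)(1+|s|)\big).
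\]
By GRH, the Hadamard product and \eqref{Explicit},
\[
\frac{4\Sigma}{\log x}\le\Re\frac{L'}L(s_0)+O(\mathcal C),\qquad\Big|\frac{L'}L(s_0)\Big|\le|P(s_0)|+\frac{2\Sigma}{\log x}.
\]
Hence both $\Sigma/\log x$ and $L'/L(s_0)$ are $O(|P(s_0)|+\mathcal C)$. Integrating \eqref{Explicit} from $s_0$ to $s_0+\infty$ now gives
\[
\log L(s_0)=\sum_{n\le x}\frac{\Lambda_f(n)}{n^{s_0}\log n}\frac{\log(x/n)}{\log x}+O\Big(\frac{|P(s_0)|+\mathcal C}{\log x}\Big).
\]
To return to $s$, put $y_\rho=(s_0-s)/(s_0-\rho)$. Then $|y_\rho|<1$ and
\[
\log L(s)=\log L(s_0)-\frac4{\log x}\frac{L'}L(s_0)+\sum_\rho\big(\log(1-y_\rho)+y_\rho\big).
\]
Since $\Re k\ge0$, we have $\Re\big(k(\log(1-y)+y)\big)\le C|y|^2$ throughout the disc $|y|<1$. Therefore, for another constant $C$,
\begin{equation}\label{Upper}
\log|L(s)^k|\le\Re\bigg(k\sum_{n\le x}\frac{\Lambda_f(n)}{n^{s_0}\log n}\frac{\log(x/n)}{\log x}\bigg)+C\,\frac{|P(s_0)|+\mathcal C}{\log x}.
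\end{equation}
With $x=\mathcal C$ the right side is $O(\mathcal C/\log\mathcal C)$. As $|\log\zeta(2s)|\le\log\LL+O(1)$, this proves \eqref{Lind}.

For \eqref{Major}, use $|P|\le2\max(\pm\Re P,\pm\Im P)$ in \eqref{Upper}. The terms $n=p^j$ with $j\ge3$ or $p\mid b$ contribute $O(\omega)$. For the other primes $p\le x$ we have $\Lambda_f(p)=\lambda_f(p)\log p$ and $\Lambda_f(p^2)=(\lambda_f(p^2)-1)\log p$. At $n=p$ and $n=p^2$,
\[
\mathbf 1_{n\le x}\,n^{s-s_0}\frac{\log(x/n)}{\log x}=1+O\Big(\frac{\log p}{\log x}\Big).
\]
So the terms that involve $\lambda_f$ make up $\sum_{p\le x}V_p+\max_iU_{x,i}$. The others give
\[
-\tfrac12\Re\Big(k\sum_{p\le x}p^{-2s}\Big)+O(\omega)=-\tfrac12\Re\big(k\log\zeta(2s)\big)+O\Big(\omega+\frac{\log T}{\log x}\Big).
\]
Together with \eqref{Factor}, this gives \eqref{Major}.
\end{proof}

\section{The contribution from the cusp forms}\label{SecCusp}

In this section we bound $\mathcal I^\flat$. The non-principal Eisenstein series are treated together with the cusp forms.

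\begin{lemma}\label{Moment}
Let $\Re s=\frac12+\frac1\LL$, $|\Im s|\le T$ and $\sqrt T\le K\le T$. If $m\mid b^\infty$ and $m\le T^{1/20}$, then
\[
\int^\flat_{|r_f|\le K}|\rho_f(m)|^2\,|D_f(s)|\,df\ll K^2b^\eps\LL^\nu(1+|s|).
\]
The same holds with $\rho_f'$ in place of $\rho_f$.
\end{lemma}

\begin{proof}
Let $d\mathbf m=K^{-2}|\rho_f(m)|^2df$ on the range of integration. In this proof, $\EE$ denotes expectation when the $\lambda_f(p)$, $p\nmid b$, are replaced by independent Sato--Tate variables. The $\lambda_f(n)$ are orthonormal in this model. So by \eqref{Hecke} and Lemma \ref{Sieve},
\begin{equation}\label{Transfer}
\int\mathcal P^2\,d\mathbf m\ll\EE[\mathcal P^2]
\end{equation}
whenever $\mathcal P$ is a real linear combination of the $\lambda_f(n)$ with $n\le T^{1/10}$ and $(n,b)=1$.

In the model, $V_p$ has mean zero and is $O(p^{-1/2})$. Put $\mathcal M=\prod_{p\le T}\EE[e^{V_p}]$, and note that each factor is at least $1$. Let $Z_p$ be a real function of $\lambda_f(p)$ with mean zero and $|Z_p|\le\delta_p$. After tilting by $e^{V_p}$, its mean is $O(\delta_pp^{-1/2})$. Hoeffding's lemma therefore gives, for $x\le T$,
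\begin{equation}\label{Model}
\EE\exp\Big(\sum_{p\le x}V_p+\sum_pZ_p\Big)\le\mathcal M\exp\Big(O\Big(\sum_p\delta_p^2+\delta_pp^{-1/2}\Big)\Big).
\end{equation}

Let $E_n(y)=\sum_{j\le n}(y/2)^j/j!$. From $|E_n(y)-e^{y/2}|\le2^{-n}e^{|y|}$ we get
\begin{align}
e^y&\le\big(1+O(e^{-n/4})\big)E_n(y)^2&&(|y|\le n/4),\label{Taylor1}\\
E_n(y)^2&\le e^y\big(1+3\cdot2^{-n}(e^{3y}+e^{-3y})\big)&&(y\in\mathbb R).\label{Taylor2}
\end{align}
Clearly also $E_n(y)^2\le e^y+e^{-y}$.

For $j\ge0$ put
\[
x_j=\exp(2^j),\qquad M_j=2^{-j}\log T,\qquad n_j=\lceil M_j^{3/4}\rceil,\qquad P_j=\sum_{x_{j-1}<p\le x_j}V_p,
\]
with $x_{-1}=1$. Let $J$ be the largest index with $M_J\ge M_*$, where $M_*$ is a large constant. Call $j$ \emph{good} for $f$ if the five sums $P_j,U_{x_j,1},\dots,U_{x_j,4}$ are at most $n_j/4$ in absolute value. The index $0$ is always good, since its sums are bounded.

Let $\mathcal F_j$ be the set of $f$ for which $j\le J$ is maximal such that $0,\dots,j$ are all good. On $\mathcal F_j$ we use \eqref{Major} with $x=x_j$, followed by \eqref{Taylor1}. This gives
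\[
|D_f(s)|\ll b^\eps\big|\zeta(2s)^{-k^2/2}\big|\,e^{O(M_j)}\sum_{i\le4}E_{n_j}(U_{x_j,i})^2\prod_{l\le j}E_{n_l}(P_l)^2.
\]
If $j<J$, one of the five sums $S$ of index $j+1$ satisfies $|S|>n_{j+1}/4$. We may then multiply the right side by $\sum_S(4S/n_{j+1})^{2a}$, where $a=\lfloor M_{j+1}/100\rfloor$. If $j=J$ we omit this factor.

We now have a bounded number of squares $\mathcal P^2$. By the Hecke relations, each $\mathcal P$ has length at most
\[
T^{1/50+4\sum_{l\le J}n_l/M_l}\le T^{1/10},
\]
provided $M_*$ is large enough. We extend the integral from $\mathcal F_j$ to all $f$ and apply \eqref{Transfer}.

To bound the resulting expectation, use \eqref{Taylor2} for the $P_l$, together with
\[
E_{n_j}(U)^2\le e^U+e^{-U},\qquad S^{2a}\le a^a\big(e^{\sqrt a\,S}+e^{-\sqrt a\,S}\big).
\]
Multiply out and apply \eqref{Model} to each term. We have
\[
\sum_{x_{l-1}<p\le x_l}\frac1p\ll1,\qquad\sum_{p\le x}\frac{\log p}{p\log x}\ll1.
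\]
So each factor $e^{\pm3P_l}$ or $e^{\pm U}$ costs a constant, and $e^{\pm\sqrt aS}$ costs $e^{O(a)}$. Since $\prod_{l\le J}(1+O(2^{-n_l}))\ll1$, we obtain for $j<J$
\[
\int_{\mathcal F_j}|D_f(s)|\,d\mathbf m\ll b^\eps\big|\zeta(2s)^{-k^2/2}\big|\,\mathcal M\,e^{O(M_j)}\Big(\frac a{n_{j+1}^2}\Big)^a.
\]
For $j=J$ the last factor is absent and $M_J\ll1$. For $j<J$ it is at most $\exp(-cM_j\log M_j)$ with $c>0$. Thus the sum over $j$ is $\ll b^\eps|\zeta(2s)^{-k^2/2}|\mathcal M$.

Finally, for $p\nmid b$,
\[
\log\EE[e^{V_p}]=\tfrac12\big(\Re(kp^{-s})\big)^2+O(p^{-3/2})=\tfrac14|kp^{-s}|^2+\tfrac14\Re(k^2p^{-2s})+O(p^{-3/2}).
\]
The main term is non-negative, so we may restore the primes dividing $b$. It follows that
\[
\big|\zeta(2s)^{-k^2/2}\big|\,\mathcal M\ll\LL^{|k|^2/4}\big|\zeta(2s)^{-k^2/4}\big|.
\]
We have $\log\zeta(2s)=-\log(2s-1)+O(1)$ for $|\Im s|\le1$, and $\log\zeta(2s)\ll\log\log(3+|s|)$ otherwise. So the last factor is $\ll(1+|s|)\LL^{\max(0,-\Re(k^2))/4}$. Since $|k|^2-\Re(k^2)=2(\Im z)^2$, the lemma follows.
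\end{proof}

\begin{proposition}\label{Cusp}
We have $\mathcal I^\flat\ll Q^{-1/2+\eps}\LL^\nu+T^{-1/50}$.
\end{proposition}

\begin{proof}
By \eqref{Hecke}, the sum over $n$ in \eqref{Spectral} equals
\[
D_f(s)\sum_{m\mid b^\infty}\frac{d_k(m)R_b(m)\rho_f(m)}{m^s}.
\]
For the terms $m\le T^{1/20}$ we move to the line $\Re u=2/\LL$, where $Y^u\ll1$. The ranges $|u|>T$ and $|r_f|>T$ are negligible, by \eqref{Lind}, Lemma \ref{Bessel} and the decay of $\widetilde W$. In the remaining range we use $|\rho_f'(1)\rho_f(m)|\le|\rho'_f(1)|^2+|\rho_f(m)|^2$ and split $|r_f|>\sqrt T$ dyadically. Lemmas \ref{Bessel} and \ref{Moment} bound the contribution by
\[
\frac{\LL^\nu}Q\sum_{b\le2Q}\frac{\mu^2(b)\,b^\eps}{\varphi(b)}\sum_{m\mid b^\infty}\frac{|d_k(m)R_b(m)|}{\sqrt m}.
\]
The inner sum is $\prod_{p\mid b}O(\sqrt p)\ll b^{1/2+\eps}$. This gives the first term of the proposition.

For $m>T^{1/20}$ we move to $\Re u=1/1000$, where $Y^u\ll T^{1/500}$. By Cauchy--Schwarz, \eqref{Lind} and Lemmas \ref{Sieve} and \ref{Bessel},
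\[
\int^\flat\big|\widehat h_u(f)\rho_f'(1)\rho_f(m)D_f(s)\big|\,df\ll(1+|u|)^{O(1)}\,T^\eps\big(1+m^{1/2+\eps}T^{-1/2}\big).
\]
As $|R_b(m)|\le\varphi(b)$, these terms contribute
\[
\ll T^{1/500-1/40+\eps}\max_{b\le2Q}\sum_{m\mid b^\infty}m^{-1/4000}\ll T^{-1/50}.\qedhere
\]
\end{proof}

\section{The contribution from the principal Eisenstein series}\label{SecEis}

For complex $\xi_1,\xi_2$ and a prime $p$, write
\[
X_i=p^{-1-\xi_i},\qquad y_1=\frac{X_1}{pX_2},\qquad y_2=\frac{X_2}{pX_1},\qquad F(X)=(1-X)^{-k},
\]
and
\begin{equation}\label{Local}
\mathcal Z_p:=\frac{X_1(1-y_1)F(X_1)-X_2(1-y_2)F(X_2)}{X_1-X_2}+\frac{p^2-p-1}{p(p-1)^2}.
\end{equation}
Define
\begin{align*}
A(\xi_1,\xi_2)&:=\prod_p\frac{\mathcal Z_p}{(1-y_1)(1-y_2)F(X_1)F(X_2)},\\
\mathcal Z(\xi_1,\xi_2)&:=\frac{\zeta(1+\xi_1)^k\,\zeta(1+\xi_2)^k}{\zeta(1+\xi_1-\xi_2)\,\zeta(1-\xi_1+\xi_2)}\,A(\xi_1,\xi_2).
\end{align*}
We shall see that $A$ is holomorphic and bounded for $-\frac25\le\Re\xi_i\le\frac1{10}$. Let $\mathcal H$ be the polygonal path through the points $-\frac13-\frac i\LL$, $\frac{1-i}\LL$, $\frac{1+i}\LL$, $-\frac13+\frac i\LL$, in this order.

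\begin{proposition}\label{Eis}
With $u=1+\xi_1+\xi_2$, we have
\[
\mathcal I_0=\frac12\int_{\mathcal H}\int_{\mathcal H}\widetilde W(u)\widetilde w(u)Y^{\xi_1+\xi_2}\mathcal Z(\xi_1,\xi_2)\frac{d\xi_1\,d\xi_2}{(2\pi i)^2}+O\big(Q^{-1+\eps}\LL^{2\Re z}+T^{-1/6+\eps}\big).
\]
\end{proposition}

\begin{proof}
Let $\rho_v(n)$ be the coefficients of the principal series attached to $v\mid N$. Summing over $a$ removes the congruence in \eqref{EisCoef}, so
\[
\rho_v(n)=\frac{n^{ir}}{\sqrt{\varphi(g)}}\Big(\frac g{vN}\Big)^{1/2+ir}\sum_{(c,N/v)=1}\frac{R_{cv}(n)}{c^{1+2ir}}.
\]
Thus $n^{-ir}\rho_v(n)$ is an Euler product. For $p^j\,\|\,n$, put $y=p^{-1-2ir}$ and
\[
\Sigma_j=\sum_{l\ge0}R_{p^l}(n)y^l=(1-y)\sum_{0\le l\le j}(py)^l.
\]
The factor at $p\nmid b$ is $\Sigma_j$. At $p\mid b$ it is
\[
y,\qquad\frac{yR_p(n)}{\sqrt{p-1}},\qquad\Sigma_j-1-yR_p(n),
\]
according as the power of $p$ in $v$ is $1$, $p$ or $p^2$. At $n=1$ these three values are $y$, $-y/\sqrt{p-1}$ and $0$.

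The Fricke involution exchanges the principal series attached to $v$ and $N/v$. Since $|y|=1/p$, we obtain
\[
\sum_{v\mid N}\overline{\rho'_v(1)}\rho_v(n)=n^{ir}\prod_{p\nmid b}(1-\overline y)\Sigma_j\;\prod_{p\mid b}\Big(\overline y(\Sigma_j-1)-\frac{R_p(n)}{p(p-1)}\Big),
\]
where $\prod_p|1-y|^2$ stands for $|\zeta(1+2ir)|^{-2}$.

Substitute $1+\xi_1=s-ir$ and $1+\xi_2=s+ir$. Then $u=1+\xi_1+\xi_2$, $\overline y=y_1$ and $y=y_2$. Put
\[
H_j=\frac{X_1^{j+1}-X_2^{j+1}}{X_1-X_2},\qquad\text{so that}\qquad X_1^j\Sigma_j=(1-y_2)H_j.
\]
The sum over $n$ and $v$ in \eqref{Spectral}, divided by $\varphi(b)$, is therefore $\prod_{p\nmid b}\mathcal E_p\prod_{p\mid b}\mathcal E'_p$, where
\begin{align*}
\mathcal E_p&=(1-y_1)(1-y_2)\sum_{j\ge0}d_k(p^j)H_j,\\
\mathcal E_p'&=-\frac1{p^2(p-1)^2}+\sum_{j\ge1}d_k(p^j)\Big(y_1(1-y_2)H_j-\Big(y_1+\frac1p\Big)X_1^j\Big).
\end{align*}
The last bracket simplifies to $X_1X_2H_{j-2}/p-H_j/p^2$, with $H_{-1}=0$. So in the region $-\frac25\le\Re\xi_i\le\frac1{10}$ we have
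\[
\mathcal E_p'\ll p^{-2},\qquad\mathcal E_p=(1-y_1)(1-y_2)F(X_1)F(X_2)\big(1+O(p^{-6/5})\big).
\]

We claim that $\mathcal E_p+\mathcal E_p'=\mathcal Z_p$. For $j\ge1$, the coefficient of $d_k(p^j)$ on the left is
\[
(1-y_2)H_j-\Big(y_1+\frac1p\Big)X_1^j=\frac{X_1^{j+1}(1-y_1)-X_2^{j+1}(1-y_2)}{X_1-X_2},
\]
as required. At $j=0$ this expression equals $1-y_1-y_2-1/p$. The constant term on the left exceeds it by
\[
\frac1p+\frac1{p^2}-\frac1{p^2(p-1)^2}=\frac{p^2-p-1}{p(p-1)^2},
\]
which proves the claim. Consequently the sum over $b\le2Q$ gives a function $\mathcal Z_Q$ of the same form as $\mathcal Z$, with $A$ replaced by a holomorphic function $A+O(Q^{-1+\eps})$.

Move the $u$-contour to $\Re u=1+2/\LL$. The change of variables $(\Im u,r)\mapsto(\Im\xi_1,\Im\xi_2)$ has Jacobian $1$. Recalling the measure $dr/\pi$, and that $2Y/Q=T/\pi$, we get
\[
\mathcal I_0=\frac T\pi\int_{(1/\LL)}\int_{(1/\LL)}\widetilde W(u)\,\widehat h_u\Big(\frac{\xi_2-\xi_1}{2i}\Big)Y^{\xi_1+\xi_2}\mathcal Z_Q(\xi_1,\xi_2)\frac{d\xi_1\,d\xi_2}{(2\pi i)^2}.
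\]
Deform both contours into $\mathcal H\cup\mathcal V$, where $\mathcal V$ is the part of the line $\Re\xi=-\frac13$ with $|\Im\xi|\ge1/\LL$. By RH we meet no singularity, and $\mathcal Z_Q\ll(T(1+|\xi_1|+|\xi_2|))^\eps$. Lemma \ref{Bessel} applies throughout, because $|\Im r|\le\frac15$.

On $\mathcal V\times\mathcal V$, the integrand decays rapidly once $|u|$ exceeds $1$ or $|r|$ exceeds $\sqrt T$. This part is therefore $O(Y^{-2/3}T^{1/2+\eps})$. The parts $\mathcal H\times\mathcal V$ and $\mathcal V\times\mathcal H$ are $O(Y^{-1/3}T^\eps)$, by the decay of $\widetilde W$.

On $\mathcal H\times\mathcal H$ we have $|r|\le\frac14$, and we insert the asymptotic formula of Lemma \ref{Bessel} at a cost $O(T^{-1+\eps})$. Finally, replacing $\mathcal Z_Q$ by $\mathcal Z$ costs
\[
\ll Q^{-1+\eps}\int_{\mathcal H}\int_{\mathcal H}\frac{|\xi_1-\xi_2|^2}{|\xi_1\xi_2|^{\Re k}}\,\big|Y^{\xi_1+\xi_2}\big|\,|d\xi_1|\,|d\xi_2|\ll Q^{-1+\eps}\LL^{2\Re k-4}.\qedhere
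\]
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Integer}}\label{SecProofs}

We have $\nu-2\Re z\ge\frac14|z-2|^2\ge0$. So by \eqref{Spectral} and Propositions \ref{Cusp} and \ref{Eis}, the moment $\langle L^z\overline L{}^2\rangle$ equals the main term of Proposition \ref{Eis} up to $O(Q^{-1/2+\eps}\LL^\nu+T^{-1/50})$.

\begin{proof}[Proof of Theorem \ref{Main}]
At $\xi_1=\xi_2=0$, the first term of \eqref{Local} is
\[
\sum_{j\ge0}\frac{d_k(p^j)}{p^j}\Big(\Big(1-\frac1p\Big)(j+1)-\frac2p\Big)=\Big(1-\frac1p\Big)^{-k}\Big(1+\frac{k-3}p\Big).
\]
Multiplying $\mathcal Z_p$ by $(1-1/p)^{2k-2}$ shows that $A(0,0)=\mathfrak a(z)$. Hence on $\mathcal H\times\mathcal H$ the integrand is
\[
-(\xi_1-\xi_2)^2\,\xi_1^{-k}\xi_2^{-k}\,e^{\LL(\xi_1+\xi_2)}\big(\mathfrak a(z)+O(|\xi_1|+|\xi_2|)\big).
\]
The $O$-term contributes $O(\LL^{2\Re z-1})$. In the main term we extend $\mathcal H$ to $-\infty$, at a cost $O(T^{-1/3+\eps})$, and expand $(\xi_1-\xi_2)^2$. Hankel's formula for $1/\Gamma$ gives
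\[
\mathfrak a(z)\LL^{2k-4}\Big(\frac1{\Gamma(k-1)^2}-\frac1{\Gamma(k)\Gamma(k-2)}\Big)=\frac{\mathfrak a(z)\LL^{2z}}{\Gamma(z+1)\Gamma(z+2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cum}]
For $|\xi|\le(\log\LL)^{-1/2}$ and $z=2+\xi$, we have $\LL^{\nu-2\Re z}=\LL^{|\xi|^2/4}\ll1$. Since $\mathfrak a(2)>0$, Theorem \ref{Main} gives
\[
\EE[e^{\xi\log L}]=\frac{\langle L^{2+\xi}\overline L{}^2\rangle}{\langle|L|^4\rangle}=\frac{12\,\mathfrak a(2+\xi)\,\LL^{2\xi}}{\mathfrak a(2)\Gamma(3+\xi)\Gamma(4+\xi)}\big(1+O(Q^{-1/2+\eps}+\LL^{-1})\big).
\]
The left side is holomorphic in $\xi$. Take logarithms and apply Cauchy's estimate on this disc. For the last assertion, note that $\Re\kappa_3=\EE[\mathcal X^3]-3\,\EE[\mathcal X\mathcal Y^2]$ and $-\psi''(3)-\psi''(4)=4\zeta(3)-\frac{247}{54}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Integer}]
For integer $k$ the function $\mathcal Z$ is meromorphic. We close both paths $\mathcal H$ along $\Re\xi=-\frac13$, at a cost $O(T^{-1/3+\eps})$. The theorem follows on opening $\widetilde W$ and $\widetilde w$, with
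\begin{equation}\label{Pz}
P_z(x):=\frac12\operatorname*{Res}_{\xi_1=0}\operatorname*{Res}_{\xi_2=0}\mathcal Z(\xi_1,\xi_2)\,e^{x(\xi_1+\xi_2)}.
\end{equation}
The computation in the proof of Theorem \ref{Main} shows that $P_z$ has degree $2z$.
\end{proof}

\begin{remark}\label{Recipe}
To compare \eqref{Pz} with \cite{CFKRS}, take small distinct shifts $\alpha_1,\dots,\alpha_k$. In the definition of $\mathcal Z$, replace $\zeta(1+\xi)^k$ by $\prod_l\zeta(1+\xi+\alpha_l)$ and $F(X)$ by $\prod_l(1-p^{-\alpha_l}X)^{-1}$. The double residue becomes a sum over pairs $i<j$ of the residues at $(-\alpha_i,-\alpha_j)$. Each of these is $e^{-x(\alpha_i+\alpha_j)}$ times an Euler product, whose factor at $p$ is
\[
\Big(1-\frac1p\Big)^2\mathcal Z_p=\Big(1-\frac1p\Big)\frac{X_1F_{ij}(X_1)-X_2F_{ij}(X_2)}{X_1-X_2}+\frac{p^2-p-1}{p^3}.
\]
Here $F_{ij}$ is $F$ without its $i$-th and $j$-th factors. The divided difference is the local factor of the diagonal sum for
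\[
L(1-s-\alpha_i,\overline\chi)\,L(1-s-\alpha_j,\overline\chi)\prod_{l\ne i,j}L(s+\alpha_l,\chi).
\]
So these are the $\binom k2$ terms of the recipe of \cite{CFKRS}, averaged over $q$ with the local densities given in the introduction.
\end{remark}

\begin{remark}
For bounded $Q$ and real $z$, the bound of Proposition \ref{Cusp} has the order of the absolute moment $\langle|L|^{z+2}\rangle$. All the saving comes from the sum over $q$. A proof of \eqref{KS} on the line $z'=2$ for $\zeta$ itself would need an asymptotic evaluation of the sum over cusp forms, which we have only bounded in absolute value.
\end{remark}

\end{document}
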